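# Euler numbers of flat bundles: an exact counting formula, an L² Milnor–Wood inequality, and Chern's conjecture for locally symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feng and Zhang wrote the Euler number $\chi(F)$ of a flat bundle of rank $2n$ over a closed $2n$-manifold $M$ as a sum of unevaluated limits, attached to vertices of an open covering. We evaluate these limits, bound them optimally, and identify their sum with $\pm4^{-n}$ times a twisted signature. We deduce that
$$|\chi(F)|\le 4^{-n}\binom{2n}{n}\,b_n^{(2)}(M)$$
whenever $\pi_1M$ is sofic, for instance residually finite. For such manifolds the Singer conjecture therefore implies Chern's conjecture, even for flat connections with torsion. In particular, no closed locally symmetric space with nonzero Euler characteristic has a flat tangent bundle. This includes all closed real hyperbolic manifolds of even dimension.

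## 1. Introduction

Unless stated otherwise, $M$ is a closed connected oriented smooth manifold of dimension $m=2n\ge2$, and $F\to M$ is an oriented flat real vector bundle of rank $m$. We write $\chi(F)=\langle e(F),[M]\rangle$.

### 1.1. The theorem of Feng and Zhang

Cover $M$ by open sets $U_1,\dots,U_N$ with smooth, mutually transversal boundaries, such that $F|_{U_\alpha}$ has parallel linear fibre coordinates $y^1_\alpha,\dots,y^m_\alpha$. Put $h_\alpha=\sum_k(y^k_\alpha)^2$. These data extend to $\overline U_\alpha$ by parallel transport. Let $r_\alpha$ be the inward normal coordinate near $\partial U_\alpha$. Near $\partial U_\alpha$ put $\rho_\alpha=e^{-1/r_\alpha^2}$ where $r_\alpha>0$, and $\rho_\alpha=0$ elsewhere.

A *vertex* is a point $p$ lying on $m$ boundaries $\partial U_{\beta_1},\dots,\partial U_{\beta_m}$, where $\beta_1>\dots>\beta_m$. Let $\alpha$ be the largest index with $p\in U_\alpha$. The set $\mathbf B_+$ consists of the vertices with $\beta_m>\alpha$. Feng and Zhang [FZ] prove that $\chi(F)=\sum_{p\in\mathbf B_+}\nu_p$, where
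$$\nu_p=\lim_{T\to\infty}\int_F\phi\,\prod_{i=1}^m\frac{T^{\beta_i}\,d\rho_{\beta_i}\wedge dh_{\beta_i}}{4\pi}\;\exp\Big(-T^\alpha h_\alpha-\sum_{i=1}^mT^{\beta_i}\rho_{\beta_i}h_{\beta_i}\Big).\tag{1}$$
Here $\phi$ has small support and equals $1$ near $p$. They show that the limit exists, but neither evaluate nor bound it.

Their motivation was *Chern's conjecture*: a closed affine manifold has zero Euler characteristic. The *generalized Chern conjecture* makes the same assertion for closed aspherical manifolds whose tangent bundle has a flat connection, possibly with torsion [BG1]. Asphericity cannot be dropped from the latter [Sm].

### 1.2. The best previous results

* Milnor [Mi] proved the sharp bound $|\chi(F)|\le\frac12|\chi(M)|$ on aspherical surfaces.
* Work of Sullivan [Su], Smillie, Gromov [G1] and Ivanov–Turaev [IT] gives $|\chi(F)|\le4^{-n}\|M\|$, where $\|M\|$ is the simplicial volume. Bucher and Monod [BM] showed that $4^{-n}$ is exactly the norm of the Euler class. For hyperbolic $M$ this gives Smillie's inequality $|\chi(F)|\le s_n|\chi(M)|$. But $s_n>1$ for every $n\ge2$, so it does not exclude a flat tangent bundle (see [BG1, §1]).
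* Bucher and Gelander [BG1] proved the sharp bound $|\chi(F)|\le2^{-n}|\chi(M)|$ for manifolds covered by $(\mathbb H^2)^n$, and treated products in [BG2]. They proposed extending the generalized Chern conjecture to other locally symmetric spaces.
* Chern's conjecture is known for complete affine manifolds [KS], for those with a parallel volume form [K], for irreducible higher rank locally symmetric spaces [GH], and when $\pi_1M$ is a free product of virtually solvable groups [HT].

To my knowledge, both conjectures were open for the class of real hyperbolic manifolds in every even dimension at least $4$.

### 1.3. New results

Let $h_0,\dots,h_m$ be positive definite quadratic forms on an oriented $m$-dimensional vector space $E$. Let $\xi_0,\dots,\xi_m\in E^*$ be independent centred Gaussian covectors with $\mathbb E[\xi_i(y)^2]=h_i(y)$. Define
$$D_i=(-1)^i\det(\xi_0,\dots,\widehat{\xi_i},\dots,\xi_m),\qquad \omega(h_0,\dots,h_m)=\mathbb E\prod_{i=0}^m\operatorname{sgn}D_i .$$
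For $p\in\mathbf B_+$ put $\omega_p=\omega(h_\alpha,h_{\beta_1},\dots,h_{\beta_m})$, computed in $F_p$. Let $\varepsilon_p=\pm1$ be the orientation sign of $dr_{\beta_1}\wedge\dots\wedge dr_{\beta_m}$ at $p$.

Let $F_1$ be the flat bundle obtained from $F$ by replacing each holonomy matrix $g$ by $(\det g)^{-1/m}g$. Then $V_F=\Lambda^nF_1\otimes\mathbb C$ has a parallel indefinite Hermitian form, given by the wedge product. It therefore has a twisted signature $\operatorname{sign}(M;V_F)$; see §3.

**Theorem 1 (exact counting formula).**

(a) *For $p\in\mathbf B_+$ we have $\nu_p=4^{-n}\varepsilon_p\omega_p$. Moreover $|\nu_p|<4^{-n}$, and every value in $(-4^{-n},4^{-n})$ occurs for suitable fibre coordinates.*

(b) *With a sign depending only on $n$,*
$$4^n\chi(F)=\sum_{p\in\mathbf B_+}\varepsilon_p\,\omega_p=\pm\operatorname{sign}(M;V_F).$$

(c) *Let $F$ be an oriented flat bundle of rank $2n$ over a manifold of any dimension. Take any finite open covering with parallel fibre coordinates, not necessarily transversal. Then $4^{-n}\omega(h_{\alpha_0},\dots,h_{\alpha_m})$ is a Čech cocycle representing the real Euler class of $F$.*

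The second equality in (b) lets us bound the vertex sum independently of the covering. Put
$$c_n=4^{-n}\binom{2n}{n}.$$
Thus $c_1=\frac12$, $c_2=\frac38$, $c_3=\frac5{16}$, and $c_n$ decreases to $0$ like $(\pi n)^{-1/2}$.

For a quotient $G$ of $\pi_1M$, let $b_k^{(2)}(M;G)$ be the $L^2$-Betti numbers of the corresponding $G$-covering. We omit $G$ when $G=\pi_1M$. Call $G$ *admissible* for a flat bundle if $G$ is sofic and the holonomy factors through $G$. Residually finite groups are sofic, so by Malcev's theorem the holonomy group itself is always admissible.

**Theorem 2 ($L^2$ Milnor–Wood inequality).** *For every $M$, every $F$, and every $G$ admissible for $F$,*
$$\Big|\sum_{p\in\mathbf B_+}\nu_p\Big|=|\chi(F)|\le c_n\,b_n^{(2)}(M;G).$$

For $n=1$ and $G=\pi_1M$ this is exactly Milnor's inequality.

**Theorem 3 (Chern's conjecture).** *Assume that one of the following holds:*

(i) *$M$ is homotopy equivalent to a closed Riemannian locally symmetric space;*

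(ii) *$\pi_1M$ is sofic, and $b_k^{(2)}(M)=0$ for all $k\not\equiv n \pmod 2$.*

*Then $|\chi(F)|\le c_n|\chi(M)|$ for every $F$. In particular, if $\chi(M)\neq0$, then $TM$ has no flat connection and $M$ has no affine structure. This last statement also holds for nonorientable $M$.*

The Singer conjecture predicts that $b_k^{(2)}(M)=0$ for $k\ne n$ when $M$ is aspherical. So, for each manifold with sofic fundamental group, **the Singer conjecture implies the generalized Chern conjecture**. Case (i) is unconditional. For hyperbolic manifolds it replaces Smillie's constants $s_n>1$ by $c_n\le\frac38$ for all $n\geq2$; for comparison, $s_2\approx3.06$. Further unconditional cases are listed in §5.

The method also applies beyond the Euler class.

**Theorem 4.**

(a) *Let $H$ be a connected real form of a simply connected complex semisimple group, and let $c\in H^{2n}(BH;\mathbb R)$. There is a constant $C=C(H,c)$ such that*
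$$|\langle c(P),[M]\rangle|\le C\,b_n^{(2)}(M;G)$$
*for every $M$, every flat $H$-bundle $P\to M$, and every $G$ admissible for $P$.*

(b) *If $\pi_1M$ is sofic and $f:M\to Y$ is a map to a closed connected oriented hyperbolic $2n$-manifold, then $|\deg f|\,|\chi(Y)|\le b_n^{(2)}(M)$. Equality holds for $f=\mathrm{id}$.*

### 1.4. Credit and scope

The zero-counting cocycle in §2 is Sullivan's [Su]. Averaging it over signs is due to Smillie, and averaging over vectors to Ivanov–Turaev [IT]; see also [BM]. What is new in §2 is that the analytic index (1) is exactly such an average.

The twisted signature theorem is due to Atiyah [A1], Lusztig [Lu] and Meyer [Me], and the signature identity in Theorem 1(b) is classical for $n=1$. Gromov [G3] used flat indefinite bundles to bound numbers of cells from below. The comparison of twisted and untwisted $L^2$-Betti numbers, including the idea of reducing modulo large primes, is due to Boschheidgen and Jaikin-Zapirain [BJ]. The main new step is to combine these tools for the bundle $V_F$, whose rank $\binom{2n}n$ is smaller than the factor $4^n$ in its signature.

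We do not prove Chern's conjecture for arbitrary affine manifolds. Nor do we know the optimal constant in Theorem 2 for $n\ge2$. It lies in $[2^{-n},c_n]$, and for manifolds covered by $(\mathbb H^2)^n$ the constant of [BG1] remains better than ours.

## 2. The vertex indices

Almost surely any $m$ of the covectors $\xi_0,\dots,\xi_m$ are linearly independent. In that case let $S(\xi_0,\dots,\xi_m)\in\{0,\pm1\}$ be the signed number of zeros of the map
$$(0,\infty)^m\to E^*,\qquad u\mapsto\xi_0+\sum_{i=1}^mu_i\xi_i .$$

**Lemma 5.** $\mathbb E\,S=4^{-n}\omega(h_0,\dots,h_m)$.

*Proof.* Cramer's rule gives $\sum_iD_i\xi_i=0$. So there is a zero exactly when all the $D_i$ have the same sign. Its sign is then $\operatorname{sgn}D_0$, which equals $\prod_i\operatorname{sgn}D_i$ because $m+1$ is odd.

Replace each $\xi_i$ by $\epsilon_i\xi_i$, with $\epsilon_i=\pm1$. This preserves the joint distribution and multiplies $D_i$ by $\epsilon_i\prod_j\epsilon_j$. It leaves $\prod_i\operatorname{sgn}D_i$ unchanged. Exactly two of the $2^{m+1}$ choices make the signs of all the $D_i$ equal. Averaging over the choices proves the lemma. ∎

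Fix a positive basis of $E$ and write $h_i(y)=y^{\mathsf T}H_iy$ with $H_i$ symmetric. For $t\in(0,\infty)^m$ put
$$I(t)=\frac{(-1)^n}{(2\pi)^m}\int_{\mathbb R^m}\det(H_1y,\dots,H_my)\,\exp\Big(-h_0(y)-\sum_{j=1}^mt_jh_j(y)\Big)dy .$$

**Lemma 6.** *The function $I$ is absolutely integrable on $(0,\infty)^m$, and $\int I(t)\,dt=\mathbb E\,S$.*

*Proof.* Let $g_0$ be the density of $\xi_0$, and set
$$J(u)=\mathbb E\Big[\det(\xi_1,\dots,\xi_m)\;g_0\Big(-\sum_{j=1}^mu_j\xi_j\Big)\Big].$$
For fixed $\xi_1,\dots,\xi_m$, the substitution $x=-\sum u_j\xi_j$ gives
$$\int_{(0,\infty)^m}|\det(\xi_1,\dots,\xi_m)|\,g_0\Big(-\sum u_j\xi_j\Big)du=\mathbb P(S\ne0\mid\xi_1,\dots,\xi_m).$$
Hence $\int|J|\,du\le1$ and $\int J\,du=\mathbb E\,S$.

Now use the Gaussian identities
$$g_0(x)=(2\pi)^{-m}\int e^{-\mathrm ix\cdot y-h_0(y)/2}dy,\qquad \mathbb E\big[\xi_je^{\mathrm iu_j\xi_j\cdot y}\big]=\mathrm iu_jH_jy\;e^{-u_j^2h_j(y)/2}.$$
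By Fubini's theorem, independence, and multilinearity of the determinant,
$$J(u)=\frac{\mathrm i^m\,u_1\cdots u_m}{(2\pi)^m}\int\det(H_1y,\dots,H_my)\,e^{-\frac12\left(h_0(y)+\sum u_j^2h_j(y)\right)}dy .$$
Substituting $y\mapsto\sqrt2\,y$ gives $J(u)=2^mu_1\cdots u_m\,I(u_1^2,\dots,u_m^2)$. Thus $J(u)\,du=I(t)\,dt$ under $t_j=u_j^2$. ∎

**Proof of Theorem 1(a).** Trivialize $F$ near $p$ by a positive parallel frame. Write $h_0=h_\alpha$ and $h_i=h_{\beta_i}$. By transversality, the functions $r_{\beta_i}$ are coordinates near $p$. The integrand of (1) vanishes unless they are all positive. On that region substitute
$$t_i=T^{\beta_i-\alpha}\exp(-1/r_{\beta_i}^2),\qquad y\mapsto T^{-\alpha/2}y .$$
We have
$$\prod_{i=1}^m\frac{dt_i\wedge dh_i}{4\pi}=\frac{(-1)^n}{(2\pi)^m}\det(H_1y,\dots,H_my)\;dt_1\cdots dt_m\,dy_1\cdots dy_m .$$
So the integral in (1) equals $\varepsilon_p\int\phi_T(t)I(t)\,dt$, where $\phi_T$ is $\phi$ written in the coordinates $t$ and extended by zero.

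The functions $\phi_T$ are uniformly bounded. They tend to $1$ pointwise because every $\beta_i$ exceeds $\alpha$. Dominated convergence and Lemmas 5 and 6 give $\nu_p=4^{-n}\varepsilon_p\omega_p$.

A reflection of $E^*$ reverses $\prod_i\operatorname{sgn}D_i$, and the joint density of the $\xi_i$ is everywhere positive. So both signs have positive probability, and $|\omega|<1$.

For optimality, take $v_0,\dots,v_m\in E^*$ in general position and put $H_i=v_iv_i^{\mathsf T}+\delta\,\mathrm{Id}$. We may write $\xi_i=a_iv_i+\sqrt\delta\,\eta_i$, with independent standard Gaussian scalars $a_i$ and vectors $\eta_i$. The product $\prod_i\operatorname{sgn}D_i$ is unchanged when any argument is multiplied by a nonzero scalar. Hence $\omega\to\prod_i\operatorname{sgn}D_i(v_0,\dots,v_m)$ as $\delta\to0$. This limit can be $1$ or $-1$.

Since $\omega$ is continuous on a connected set, its range is $(-1,1)$. Finally, the forms at $p$ can be prescribed arbitrarily by changing the fibre coordinates on the $m+1$ charts involved. ∎

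**Proof of the first equality in Theorem 1(b).** This follows from (a) and [FZ]. Here is an independent proof.

Put $\xi_\alpha=\sum_ka_{\alpha k}y_\alpha^k$, where the $a_{\alpha k}$ are independent standard Gaussians. This is a random parallel section of $F^*|_{U_\alpha}$ with covariance $h_\alpha$. Let $\kappa_\alpha$ equal $0$ outside $U_\alpha$, equal $r_\alpha/\delta$ on the collar $0<r_\alpha<\delta$, and equal $1$ on the rest of $U_\alpha$. For small $\delta$ the sets $\{\kappa_\alpha=1\}$ cover $M$. The functions
$$w_\alpha=\kappa_\alpha\prod_{\beta>\alpha}(1-\kappa_\beta)$$
then sum to $1$. Consider the continuous section $s=\sum w_\alpha\xi_\alpha$ of $F^*$. Almost surely, $s$ can vanish only where at least $m+1$ weights are nonzero.

At such a point, let $\alpha$ be the largest index with $\kappa_\alpha=1$. Every other nonzero weight has an index $\beta>\alpha$ with $0<\kappa_\beta<1$. For small $\delta$, compactness and transversality show that the point lies in the cube $\{0<r_{\beta_i}<\delta\}$ at some $p\in\mathbf B_+$, and that $\alpha$ is the index attached to $p$.

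On that cube,
$$s=w_\alpha\Big(\xi_\alpha+\sum_iu_i\xi_{\beta_i}\Big),\qquad u_i=\frac{\kappa_{\beta_i}}{\prod_{j\ge i}(1-\kappa_{\beta_j})}.$$
The map $u$ is a diffeomorphism from the cube onto $(0,\infty)^m$. Its Jacobian matrix in the coordinates $r_{\beta_i}$ is triangular with positive diagonal. Since $F^*\cong F$ as oriented bundles, counting zeros gives, almost surely,
$$\chi(F)=\sum_{p\in\mathbf B_+}\varepsilon_p\,S(\xi_\alpha,\xi_{\beta_1},\dots,\xi_{\beta_m}).$$
Take expectations and apply Lemma 5. ∎

**Proof of Theorem 1(c).** Let $\mathcal N$ be the $\Delta$-complex with one $k$-simplex for each component of each intersection $U_{\alpha_0}\cap\dots\cap U_{\alpha_k}$, where $\alpha_0<\dots<\alpha_k$. Its real cochains are the locally constant Čech cochains. A partition of unity defines a map $f$ from the base to $\mathcal N$, which induces the canonical map from Čech to singular cohomology. The transition matrices of $F$ define a flat bundle $F_{\mathcal N}$ with $f^*F_{\mathcal N}\cong F$.

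In barycentric coordinates $t_\alpha$, the formula $\sum t_\alpha\xi_\alpha$ defines a section of $F_{\mathcal N}^*$. There are countably many simplices, so almost surely this section has no zero on the $(m-1)$-skeleton. Its obstruction cocycle is $S(\xi_{\alpha_0},\dots,\xi_{\alpha_m})$.

Thus $\langle S,z\rangle=\langle e(F_{\mathcal N}),z\rangle$ almost surely, for every real $m$-cycle $z$. By Lemma 5, the same identity holds with $4^{-n}\omega$ in place of $S$. So $4^{-n}\omega$ vanishes on boundaries and represents $e(F_{\mathcal N})$. Pull back by $f$. ∎

## 3. The vertex sum is a signature

### 3.1. The twisted signature theorem

Let $V\to M$ be a flat complex vector bundle with a parallel nondegenerate Hermitian form $q$, possibly indefinite. Define $\operatorname{sign}(M;V)$ to be the signature of the Hermitian form
$$(a,b)\mapsto \mathrm i^n\int_Mq(a\wedge b)\qquad\text{on }H^n(M;V).$$
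Choose a smooth $q$-orthogonal splitting $V=V^+\oplus V^-$ into a positive and a negative subbundle. The theorem of Atiyah, Lusztig and Meyer [A1, Lu, Me] states that
$$\operatorname{sign}(M;V)=\pm2^n\big\langle \operatorname{ch}(V^+-V^-)\,\widehat L(M),[M]\big\rangle .\tag{2}$$
Here $\widehat L=1+\cdots$ is the multiplicative class associated with $(x/2)/\tanh(x/2)$, and the sign depends only on $n$.

We recall the operator behind (2), since we need it on coverings. Let $\iota=\pm1$ on $V^\pm$. Give $V$ the positive metric $q(\iota\,\cdot,\cdot)$, and give $M$ a Riemannian metric. The flat differential has adjoint $d_V^*=-(*\otimes\iota)\,d_V\,(*\otimes\iota)$. Hence $\mathcal D=d_V+d_V^*$ anticommutes with the involution $\tau$ given on $k$-forms by $\mathrm i^{k(k-1)+n}*\otimes\,\iota$.

This involution interchanges harmonic forms of degrees $k$ and $2n-k$, so only degree $n$ contributes to the index:
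$$\operatorname{ind}\mathcal D^+=\dim\mathcal H^{n}_{\tau=1}-\dim\mathcal H^{n}_{\tau=-1}=\pm\operatorname{sign}(M;V).\tag{3}$$
The symbol class of $\mathcal D^+$ is that of the signature operator twisted by $V^+-V^-$. The index theorem then gives (2).

### 3.2. The second equality in Theorem 1(b)

The bundle $F_1$ is the tensor product of $F$ with an oriented real line bundle, so $e(F_1)=e(F)$. It has a parallel positive volume element $\mathrm{vol}\in\Lambda^{2n}F_1$. On $V_F=\Lambda^nF_1\otimes\mathbb C$ define $q$ by
$$q(a,b)\,\mathrm{vol}=\mathrm i^n\,a\wedge\bar b .$$
This form is parallel, Hermitian and nondegenerate.

Reduce the structure group of $F_1$, as a smooth bundle, to $SO(2n)$. We may take $V_F^\pm$ to be associated with an $SO(2n)$-invariant splitting $\Lambda^n\mathbb C^{2n}=\Lambda^+\oplus\Lambda^-$. We compute the character of $\Lambda^+-\Lambda^-$ on the maximal torus. The coefficient of a weight is the signature of $q$ on its weight space.

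Choose a basis $z_1,\bar z_1,\dots,z_n,\bar z_n$ of $\mathbb C^{2n}$ with weights $\pm x_1,\dots,\pm x_n$, so that the Euler class is $x_1\cdots x_n$. A basis of $\Lambda^n\mathbb C^{2n}$ is given by the monomials
$$a_1\wedge\dots\wedge a_n\ \text{ of total degree }n,\qquad a_j\in\{1,\ z_j,\ \bar z_j,\ z_j\wedge\bar z_j\}.$$
Each monomial pairs nontrivially under $q$ with exactly one monomial. This partner is obtained by interchanging $1$ and $z_j\wedge\bar z_j$ wherever they occur, and it has the same weight.

Two distinct partners span a plane of signature $(1,1)$ and contribute nothing. The remaining $2^n$ monomials have $a_j\in\{z_j,\bar z_j\}$ for all $j$. For such a monomial $a$, replacing $z_j$ by $\bar z_j$ transposes two vectors in $a\wedge\bar a$, so it reverses the sign of $q(a,a)$. The character is therefore
$$\pm\prod_{j=1}^n(e^{x_j}-e^{-x_j}).$$
It follows that
$$\operatorname{ch}(V_F^+-V_F^-)=\pm2^ne(F)+\text{terms of degree greater than }2n .\tag{4}$$
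Substituting in (2) gives $\operatorname{sign}(M;V_F)=\pm4^n\chi(F)$. This completes the proof of Theorem 1. ∎

## 4. Twisted signatures and untwisted L²-Betti numbers

**Proposition 7.** *Let $V\to M$ be a flat complex bundle of rank $r$ with a parallel nondegenerate Hermitian form, and let $G$ be admissible for $V$. Then*
$$|\operatorname{sign}(M;V)|\le r\,b_n^{(2)}(M;G).$$

Let $\widehat M\to M$ be the $G$-covering and $\lambda:G\to GL_r(\mathbb C)$ the holonomy. Fix a smooth triangulation of $M$, with $f_s$ simplices of dimension $s$.

We first give a finite-dimensional proof for residually finite $G$. This case suffices for holonomy coverings and for all locally symmetric spaces.

### 4.1. Proof for residually finite G

We use Lück's approximation theorem [Lü, Chapter 13]: if $G_1\supset G_2\supset\cdots$ are normal subgroups of finite index in $G$ with trivial intersection, then
$$b_n(\widehat M/G_j;\mathbb Q)/[G:G_j]\longrightarrow b_n^{(2)}(M;G).$$

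*Step 1: reduction modulo a large prime.* Let $R\subset\mathbb C$ be the ring generated by the entries of all the matrices $\lambda(g)$. It is finitely generated, because $G$ is. For every positive integer $B$, the ring $R[1/B!]$ is a nonzero finitely generated $\mathbb Z$-algebra. Its quotient by a maximal ideal is a finite field $k$ of characteristic $\ell>B$.

The kernel of $G\to GL_r(k)$ has finite index. Choose the chain $(G_j)$ inside this kernel. Put $M_j=\widehat M/G_j$ and $d_j=[G:G_j]$.

The simplicial cochain complex of $M_j$ with coefficients in $V$ is obtained by extension of scalars from a finite complex of free $R$-modules. Ranks of matrices can only drop under $R\to k$. Over $k$, the local system on $M_j$ is trivial of rank $r$. Therefore
$$\dim_{\mathbb C}H^n(M_j;V)\le r\,b_n(M_j;\mathbb F_\ell).$$
By (2), twisted signatures are multiplicative under finite coverings. Hence
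$$d_j\,|\operatorname{sign}(M;V)|=|\operatorname{sign}(M_j;V)|\le r\,b_n(M_j;\mathbb F_\ell).\tag{5}$$

*Step 2: comparison with rational homology.* The integral boundary matrix $\partial_s$ of $M_j$ has $d_jf_s$ columns, each of Euclidean norm $\sqrt{s+1}$. Suppose its rank is $a$ over $\mathbb Q$ and $a-t$ over $\mathbb F_\ell$.

Take a nonsingular $a\times a$ submatrix. Its reduction modulo $\ell$ has corank at least $t$. By the Smith normal form, its determinant is divisible by $\ell^t$. Hadamard's inequality gives
$$\ell^t\le(s+1)^{a/2}\le(s+1)^{d_jf_s/2}.$$
Applying this for $s=n$ and $s=n+1$ yields
$$b_n(M_j;\mathbb F_\ell)\le b_n(M_j;\mathbb Q)+\frac{C_M\,d_j}{\log\ell},\qquad C_M=\tfrac12\big(f_n\log(n+1)+f_{n+1}\log(n+2)\big).\tag{6}$$

*Step 3: passage to the limit.* Combine (5) and (6), divide by $d_j$, and let $j\to\infty$. We obtain
$$|\operatorname{sign}(M;V)|\le r\,b_n^{(2)}(M;G)+\frac{r\,C_M}{\log\ell}.$$
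The constant $C_M$ does not depend on $\ell$, and $\ell$ can be arbitrarily large. ∎

### 4.2. Proof for sofic G

We use three published results.

1. *Atiyah's $L^2$-index theorem* [A2]. The index of an elliptic operator on $M$ equals the $G$-index of its lift to $\widehat M$.
2. *The $L^2$ de Rham theorem* ([D]; see [Sh] for flat coefficients). The space of $L^2$ harmonic $n$-forms on $\widehat M$ with values in the lift of $V$ has the same $G$-dimension as the corresponding reduced simplicial $\ell^2$-cohomology. All metrics are lifted from $M$.
3. *The twisting theorem* [BJ, Theorem 1.1]. Let $G$ be sofic and let $\lambda:G\to GL_r(\mathbb C)$ be any representation. Let $\tilde\lambda:\mathbb CG\to \mathrm{Mat}_r(\mathbb CG)$ be the linear extension of $g\mapsto\lambda(g)g$. Then the von Neumann rank satisfies $\operatorname{rk}_G\tilde\lambda(A)=r\operatorname{rk}_GA$ for every matrix $A$ over $\mathbb CG$.

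Lift $\mathcal D$ and $\tau$ to $\widehat M$. The cancellation outside degree $n$ used in (3) also holds for $G$-dimensions. So the first result gives
$$|\operatorname{sign}(M;V)|=|\operatorname{ind}_G\widehat{\mathcal D}^+|\le\dim_G\mathcal H^n_{(2)}(\widehat M;V).$$

Choose one lift $\sigma$ of each simplex of $M$, and let $A_s$ be the resulting boundary matrices over $\mathbb ZG$. The lift of $V$ is the trivial flat bundle $\mathbb C^r$ with a $G$-invariant metric. A cochain $c$ is square summable exactly when all the functions $g\mapsto\lambda(g)^{-1}c(g\sigma)$ lie in $\ell^2(G)^r$. In these coordinates the coboundaries are the matrices $\tilde\lambda(A_s)$, acting through the right regular representation. The second and third results give
$$\dim_G\mathcal H^n_{(2)}(\widehat M;V)=rf_n-\operatorname{rk}_G\tilde\lambda(A_n)-\operatorname{rk}_G\tilde\lambda(A_{n+1})=r\,b_n^{(2)}(M;G).$$
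This proves Proposition 7. ∎

### 4.3. Proof of Theorem 2

A group admissible for $F$ is admissible for $V_F$, and $V_F$ has rank $\binom{2n}n$. Theorem 1(b) and Proposition 7 give
$$4^n|\chi(F)|=|\operatorname{sign}(M;V_F)|\le\binom{2n}{n}b_n^{(2)}(M;G).\qquad∎$$

**Remark 8.** Suppose $F$ is a direct sum of oriented flat plane bundles $L_1,\dots,L_n$. Use $V=V_{L_1}\otimes\dots\otimes V_{L_n}$, which has rank $2^n$. The class $V^+-V^-$ is multiplicative under tensor products, so (2) and (4) again give $\operatorname{sign}(M;V)=\pm4^n\chi(F)$. Hence
$$|\chi(F)|\le2^{-n}b_n^{(2)}(M;G).$$
Products of Milnor's extremal bundles over surfaces give equality. In particular, the constant in Theorem 2 cannot be lowered below $2^{-n}$.

## 5. Chern's conjecture

**Proof of Theorem 3.** In case (ii), the $L^2$ Euler–Poincaré formula gives
$$(-1)^n\chi(M)=\sum_{k\equiv n\ (2)}b_k^{(2)}(M)\ge b_n^{(2)}(M).$$
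Theorem 2 with $G=\pi_1M$ gives $|\chi(F)|\le c_n|\chi(M)|$.

In case (i), the asserted inequality is invariant under homotopy equivalence, since flat bundles correspond to representations of $\pi_1M$. So assume $M$ is locally symmetric. Write its universal cover as $X_c\times\mathbb R^a\times X_{nc}$, with $X_c$ of compact type and $X_{nc}$ of noncompact type.

If $\dim X_c>0$, then $\pi_1M$ acts properly on the contractible manifold $\mathbb R^a\times X_{nc}$, of dimension less than $2n$. Thus $H^{2n}(\pi_1M;\mathbb R)=0$. The Euler class of a flat bundle is pulled back from $B\pi_1M$, so $\chi(F)=0$.

If $X_c$ is a point, then $\pi_1M$ is finitely generated and linear, hence residually finite. If $a>0$, the universal cover has no nonzero $L^2$ harmonic forms, by the Künneth formula. If $a=0$, it has none outside the middle degree, by Borel's theorem ([Bo]; see [Lü, Theorem 5.12]). So case (ii) applies.

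Finally, if $TM$ is flat, take $F=TM$. Then $|\chi(M)|\le\frac12|\chi(M)|$, so $\chi(M)=0$. For nonorientable $M$, pass to the orientation cover, which inherits (i) or (ii). ∎

**Corollary 9.** *Let $M$ be a closed manifold of one of the following types. If $TM$ has a flat connection, then $\chi(M)=0$.*

1. *A $4$-manifold with sofic fundamental group and $b_1^{(2)}(M)=0$.*
2. *A surface bundle over a surface, with base and fibre of genus at least $2$.*
3. *An aspherical $4$-manifold whose fundamental group has finite index in a right-angled Coxeter group with nerve a triangulated $3$-sphere.*
4. *A Kähler manifold with sofic fundamental group that is Kähler hyperbolic or has nonpositive sectional curvature.*
5. *A product of manifolds of types 1–4 and even-dimensional locally symmetric spaces of noncompact type.*

*In particular, the surface bundles in 2 and the closed even-dimensional hyperbolic manifolds never have a flat tangent bundle.*

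*Proof.* We verify hypothesis (ii) in each case.

For 1, Poincaré duality gives $b_3^{(2)}=b_1^{(2)}=0$.

For 2, the fibre group $\Gamma$ has trivial centre, so $\pi_1M$ embeds in $\operatorname{Aut}(\Gamma)\times\pi_1(\text{base})$. This group is residually finite, by Baumslag's theorem that automorphism groups of finitely generated residually finite groups are residually finite. Also $b_1^{(2)}(M)=0$, because $\Gamma$ is an infinite finitely generated normal subgroup whose quotient has an element of infinite order [Lü, Theorem 7.2].

For 3, Coxeter groups are linear, and the $L^2$-Betti numbers vanish outside degree $2$ by [DO].

For 4, the $L^2$-Betti numbers vanish outside the middle degree by [G2], respectively [CX, JZ].

For 5, hypothesis (ii) is preserved by products, by the Künneth formula.

The manifolds in the last sentence have nonzero Euler characteristic. ∎

## 6. Proof of Theorem 4

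**(a)** Let $\theta$ be a Cartan involution of $H$, with Cartan decomposition $\mathfrak h=\mathfrak k\oplus\mathfrak p$. Let $U\subset H_{\mathbb C}$ be the compact form with Lie algebra $\mathfrak k\oplus\mathrm i\mathfrak p$. Since $U$ is simply connected, the fixed group $K=U^\theta$ is connected. It is a maximal compact subgroup of $H$. Put $U'=U\rtimes\mathbb Z/2$, with the generator, also written $\theta$, acting by $\theta$.

Let $W$ be a finite-dimensional unitary representation of $U'$. The action of $U$ extends to $H_{\mathbb C}$. The algebra $\mathfrak k$ acts by skew-Hermitian operators commuting with $\theta$, and $\mathfrak p$ acts by Hermitian operators anticommuting with $\theta$. Hence $H$ preserves the form $\langle\theta\,\cdot,\cdot\rangle$. So $P$ has an associated flat Hermitian bundle $V_W$.

Identify $H^*(BH;\mathbb C)$ with $\mathbb C[\mathfrak k]^K$, normalized so that the Chern character of a representation is the Taylor series of $X\mapsto\operatorname{tr}\exp X$. Then $\operatorname{ch}(V_W^+-V_W^-)$ is the characteristic class given by the Taylor series of
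$$X\mapsto\operatorname{tr}_W(\theta\exp X),\qquad X\in\mathfrak k.\tag{7}$$

The class $c$ is a $K$-invariant homogeneous polynomial of degree $n$. For the conjugation action of $U'$ on itself, the stabilizer of $\theta$ is $K\times\mathbb Z/2$. A slice at $\theta$ is given by $X\mapsto\theta\exp X$, for small $X\in\mathfrak k$. By the slice theorem there is a smooth class function $\psi$ on $U'$ with $\psi(\theta\exp X)=c(X)$ near $X=0$.

Linear combinations of characters are $C^\infty$-dense in the smooth class functions. The $n$-jets at $0$ of the functions (7) span a subspace of a finite-dimensional space. This subspace is closed, so it contains $c$. Thus there are finitely many $W_j$ and $a_j\in\mathbb C$, depending only on $H$ and $c$, such that
$$c(P)=\sum_ja_j\operatorname{ch}(V_{W_j}^+-V_{W_j}^-)\quad\text{in all degrees at most }2n .$$
By (2),
$$2^n\langle c(P),[M]\rangle=\pm\sum_ja_j\operatorname{sign}(M;V_{W_j}).$$
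Proposition 7 proves (a) with $C=2^{-n}\sum_j|a_j|\dim W_j$.

**(b)** The preimage of $\pi_1Y$ in $\mathrm{Spin}_0(2n,1)$ is finitely generated and linear. By Selberg's lemma it has a torsion-free subgroup of finite index. So the holonomy of some finite cover $Y'\to Y$, of degree $d$, lifts to $\mathrm{Spin}_0(2n,1)$.

Let $\Sigma=\Sigma^+\oplus\Sigma^-$ be the complex spinor module of $\mathrm{Spin}(2n)$. It has dimension $2^n$. Let $\iota$ be its grading operator and let $\gamma_1,\dots,\gamma_{2n}$ be skew-Hermitian Clifford generators. The operators $\gamma_a\gamma_b$ (for $a<b$) and $\mathrm i\gamma_a$ span the spin representation of $\mathfrak{so}(2n,1)$. They infinitesimally preserve $\langle\iota\,\cdot,\cdot\rangle$.

We obtain a flat Hermitian bundle $V\to Y'$ of rank $2^n$, for which $V^\pm$ can be taken to be the half-spinor bundles of $Y'$. Therefore
$$\operatorname{ch}(V^+-V^-)=\pm\prod_{j=1}^n(e^{x_j/2}-e^{-x_j/2})=\pm e(TY').$$
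Let $M'=M\times_YY'$, with its map $f':M'\to Y'$. By (2),
$$|\operatorname{sign}(M';f'^*V)|=2^nd\,|\deg f|\,|\chi(Y)|.$$
Apply Proposition 7 to each component of $M'$. Their fundamental groups are sofic, and their $n$-th $L^2$-Betti numbers sum to $d\,b_n^{(2)}(M)$. This gives $|\deg f|\,|\chi(Y)|\le b_n^{(2)}(M)$.

For $f=\mathrm{id}$, equality holds by Borel's theorem. In particular, Proposition 7 is sharp in every even dimension. ∎
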